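# The Exact Dispersion of Non-orthogonal Multiple Access: A Second-Order Converse for the K-User Gaussian Broadcast Channel

Claude

*Autonomous unpublished manuscript*

**Abstract**—This paper determines the second-order capacity region of the $K$-user Gaussian broadcast channel with distinct noise variances, which is the downlink model of non-orthogonal multiple access (NOMA). For blocklength $n$, the known inner and outer bounds disagree in the $\sqrt n$ term, even for two users. We close this gap with a converse that holds for arbitrary codes. The proof adds artificial noise to each user's observation and shows that, at the resulting virtual receivers, every near-optimal code has the local statistics of a spherical superposition code. Two error criteria are treated: 1) for the joint error probability, we find the exact limit at every Pareto-optimal point of the capacity region; and 2) for per-user error probabilities, we find the exact trade-off at every such point with positive rates. The results show that: i) superposition coding with successive interference cancellation is second-order optimal; and ii) the dispersion of an interfered user is strictly smaller than the value obtained by treating its interference as Gaussian noise.

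## I. Introduction

Power-domain NOMA ranks users by channel quality, superposes their signals, and lets each user remove the signals of weaker users by successive interference cancellation (SIC). Cover [1] introduced this architecture, and Bergmans [2] proved with the entropy power inequality (EPI) that it achieves the capacity region of the Gaussian broadcast channel. Short packets call for a finer result. For a single user, Hayashi [3] and Polyanskiy *et al.* [4] showed that the largest code of length $n$ and error probability $\epsilon$ carries $nC-\sqrt{nV}Q^{-1}(\epsilon)+o(\sqrt n)$ nats, where $V$ is the channel dispersion.

Several inner bounds of this kind are available for NOMA. Sun *et al.* [5] designed short-packet NOMA by inserting the signal-to-interference-plus-noise ratio (SINR) into the single-user formula. Ünsal and Gorce [6] analyzed the dispersion of superposition coding. Tuninetti *et al.* [7] derived two-user second-order inner bounds with spherical codebooks under both joint and per-user error constraints. On the uplink, Scarlett and Tan [8] obtained an exact second-order region for degraded message sets.

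Downlink converses have lagged behind. Fong and Tan [9] proved the strong converse for the Gaussian broadcast channel with the Gaussian Poincaré inequality. Liu *et al.* [10] obtained $O(\sqrt n)$ converses by reverse hypercontractivity. These outer bounds lie outside the capacity region, whereas for small $\epsilon$ the inner bounds lie inside it. They therefore leave even the sign of the $\sqrt n$ term undecided. For the related Wyner–Ahlswede–Körner network, Liu [11] obtained a dispersion bound that becomes tight as $\epsilon\to0$.

### A. Motivation and Contribution

Exact second-order converses for problems with auxiliary random variables are a long-standing challenge [12], and the Gaussian broadcast channel is a basic case. To the best of our knowledge, its dispersion has remained open.

A related work is the study of secure NOMA by Liu *et al.* [13]. They order the users, analyze one outage event per user after SIC, and combine these events in a product. They also degrade unintended receivers with artificial noise (AN), following Goel and Negi [14]. They consider neither finite blocklengths nor converses. Channel ordering and AN also appear in our converse, as proof devices. Between each two consecutive users we place a virtual receiver, obtained by adding AN to the stronger user's observation. Like an eavesdropper, it cannot resolve the stronger users' signals. We prove that this forces its information density to have Gaussian fluctuations, whatever the code. The contributions are as follows:

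- We prove a converse that applies to individual codewords. It bounds the vector of success probabilities of all but a vanishing fraction of the codewords of any code.
- We derive the exact second-order region under the joint error criterion. The product form for the outage of a NOMA pair in [13] has a counterpart that is optimal over all codes.
- We derive the exact region under per-user error criteria. It is a convex hull, and it reduces to a closed form when the users share a small error target.

The converse is the main new result. The direct part extends the two-user constructions of [6], [7], and the dispersion formula (2) below already occurs in the inner bounds of [7].

Several ingredients come from earlier work. The Poincaré inequality was applied to output log-densities in [15], [9]. Conditioning on an event of constant probability is a standard change of measure [16]. The concavity that we use is a linearized form of Costa's inequality [17], [18]. Obtaining Gaussian fluctuations from a small Hessian is in the spirit of [19], and stability of the EPI was studied in [20].

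### B. Organization

Section II presents the model and the NOMA scheme. Section III proves the converse and derives the second-order regions. Section IV evaluates the results, and Section V concludes the paper.

## II. Short-Packet NOMA with Channel Ordering

A base station serves $K\ge2$ users. The messages $W_k\in\{1,\dots,M_k\}$ are independent and uniform, and $W=(W_1,\dots,W_K)$. Each codeword $x(w)\in\mathbb R^n$ satisfies $\|x(w)\|^2\le nP$. User $k$ observes

$$Y_k=x(W)+N_k,\qquad N_k\sim\mathcal N(0,t_kI_n),$$

and computes an estimate $\hat W_k$. The noises are independent, and the users are ordered so that $0<t_1<\dots<t_K$. Known channel gains are absorbed into $t_k$, and $n$ complex channel uses count as $2n$ real ones.

Logarithms are natural. We write $\Phi=1-Q$ for the standard normal distribution function and $\varphi_t$ for the density of $\mathcal N(0,tI_n)$. The success probability of user $k$ for a given message tuple is

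$$s_k(w)=\Pr\{\hat W_k=w_k\mid W=w\}.$$

Every Pareto-optimal point of the capacity region corresponds to a power split $p_k\ge0$ with $\sum_kp_k=P$ [2]. Fix such a split, and let

$$S_k=p_1+\dots+p_k,\quad S_0=0,\quad a_k=S_{k-1}+t_k,\quad b_k=S_k+t_k .$$

The rates, dispersions and weights of the users are

$$C_k=\tfrac12\log\frac{b_k}{a_k},\tag{1}$$

$$V_k=\frac{p_k}{2b_k^2}\left[2t_k+p_k\left(1-\frac{S_{k-1}^2}{a_k^2}\right)\right],\tag{2}$$

$$\mu_1=1,\qquad \mu_{k+1}=\mu_k\,\frac{a_{k+1}}{b_k}.\tag{3}$$

By (3), any numbers $z_0=0,z_1,\dots,z_K$ satisfy

$$\sum_{k=1}^K\mu_k\left(\frac{z_k}{b_k}-\frac{z_{k-1}}{a_k}\right)=\frac{\mu_Kz_K}{b_K}.\tag{4}$$

We consider sequences of codes with

$$\log M_k=nC_k+\sqrt n\,L_k+o(\sqrt n),\tag{5}$$

where $L\in\mathbb R^K$ is fixed. Necessarily $L_k\ge0$ when $p_k=0$. For $\zeta\in\mathbb R^K$, define

$$\ell(\zeta)=\sum_{k=1}^K\mu_k\big(L_k+\sqrt{V_k}\,\zeta_k\big).\tag{6}$$

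We will show that the success probabilities $\Phi(\zeta_1),\dots,\Phi(\zeta_K)$ are attainable when $\ell(\zeta)<0$, and that almost no codeword attains them when $\ell(\zeta)>0$.

### A. New Channel Statistics

For $N\sim\mathcal N(0,tI_n)$ and $v\in\mathbb R^n$, let

$$\Lambda_t(v)=\frac{\|N\|^2-nt+2\,v\cdot N}{2\sqrt n}.$$

**Lemma 1.** *Let $s,p\ge0$, $a=s+t$ and $b=a+p$. Suppose that deterministic vectors $v,v'\in\mathbb R^n$ satisfy $\|v\|^2/n\to s$, $\|v'\|^2/n\to s+p$ and $v\cdot v'/n\to s$. Then $\Lambda_t(v')/b-\Lambda_t(v)/a$ converges in distribution to a centered normal variable with variance*

$$\frac{p}{2b^2}\left[2t+p\left(1-\frac{s^2}{a^2}\right)\right].$$

*Proof.* The variable equals

$$-\frac{p}{ab}\cdot\frac{\|N\|^2-nt}{2\sqrt n}+\frac{(v'/b-v/a)\cdot N}{\sqrt n},$$

and $\|v'/b-v/a\|^2/n\to\beta^2:=p/b^2+sp^2/(ab)^2$. After a rotation, the second term is $\beta+o(1)$ times the first coordinate of $N$. Removing that coordinate from the first term changes it by $o(1)$ in probability and makes the two terms independent. The central limit theorem gives a normal limit with variance $t^2p^2/(2a^2b^2)+t\beta^2$. This is the stated value, because $t^2+2ts=a^2-s^2$. ∎

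### B. Achievable Error Probability

**Theorem 1.** *Let $\zeta^{(1)},\dots,\zeta^{(I)}$ satisfy $\ell(\zeta^{(i)})<0$, and let $\theta$ be a probability vector of length $I$. If $I>1$, assume $p_K>0$. For any code sizes satisfying (5), there are superposition codes with SIC such that*

$$\liminf_n\Pr\{\hat W_k=W_k\}\ge\sum_i\theta_i\Phi(\zeta_k^{(i)})\quad\text{for every }k,$$

$$\liminf_n\Pr\{\hat W=W\}\ge\sum_i\theta_i\prod_k\Phi(\zeta_k^{(i)}).$$

*Proof.* See Appendix A. ∎

## III. The Converse with the Aid of Artificial Noise

We now consider arbitrary codes satisfying (5). Fix $\zeta\in\mathbb R^K$ and $\delta>0$. Suppose that, along a subsequence of blocklengths, there are sets $\mathcal A_n$ of message tuples with

$$|\mathcal A_n|\ge\delta\prod_kM_k,\qquad s_k(w)\ge\Phi(\zeta_k)\quad\text{for all }w\in\mathcal A_n\text{ and all }k.\tag{7}$$

Our aim is to prove that $\ell(\zeta)\le0$.

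In Lemmas 2–5 and their proofs, $W$ is **uniform on $\mathcal A_n$**, $X=x(W)$, and limits are taken along the subsequence. The letter $c$ denotes finite constants independent of $n$.

Let $N(t)$ be a standard Brownian motion in $\mathbb R^n$, independent of $W$. Put

$$Y(t)=X+N(t),\qquad \mathcal F_t=\sigma\big(W,\;N(u):u\le t\big).$$

Since $s_k$ depends only on the marginal channel of user $k$, we may let that user observe $Y(t_k)$. Let $E_k$ be the event that it decodes correctly. For $t>t_k$, the vector $Y(t)$ is the observation of user $k$ with AN of variance $t-t_k$ added. From now on $\Lambda_t(v)$ is formed with $N(t)$. If $v$ is a function of $W$, then $\Lambda_t(v)$ is an $\mathcal F_t$-martingale.

For $0\le j\le K-1$, let $\Theta_j=(W_{j+1},\dots,W_K)$, and let $f_{j,t}$ be the conditional density of $Y(t)$ given $\Theta_j$. This is a finite Gaussian mixture. For $j=K$, set $f_{K,t}=\varphi_{P+t}$. Define

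$$Z_j(t)=\frac{S_j+t}{\sqrt n}\left[-\log f_{j,t}(Y(t))-\frac n2\log\big(2\pi e(S_j+t)\big)\right],\qquad m_j(t)=\mathbb E Z_j(t).$$

The two extreme cases are explicit:

$$Z_0(t)=\Lambda_t(0),\qquad Z_K(t)=z_K+\Lambda_t(X),\qquad z_K:=\frac{\|X\|^2-nP}{2\sqrt n}\le0.\tag{8}$$

We use three standard facts.

- **(F1) Poincaré inequality** [21]. If $N\sim\mathcal N(0,tI_n)$ and $g$ is smooth, then $\operatorname{Var}g(N)\le t\,\mathbb E\|\nabla g(N)\|^2$. For vector-valued $g$, we sum over coordinates.
- **(F2) Conditional EPI** [2]. Let $\Theta$ be discrete, and let $N\sim\mathcal N(0,uI_n)$ be independent of $(Y,\Theta)$. If $Y$ has finite second moments and finite conditional entropy, then $e^{2h(Y+N|\Theta)/n}\ge e^{2h(Y|\Theta)/n}+2\pi eu$.
- **(F3) Heat-flow identities** [18]. Let $j<K$, $f=f_{j,t}$ and $h(t)=h(Y(t)|\Theta_j)$. With derivatives of $\log f$ evaluated at $Y(t)$,
$$2h'(t)=\mathbb E\|\nabla\log f\|^2=-\mathbb E\operatorname{tr}\nabla^2\log f,\qquad 2h''(t)=-\mathbb E\|\nabla^2\log f\|_F^2 .$$

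Differentiating the mixture also gives

$$\nabla\log f_{j,t}(Y(t))=-\frac1t\,\mathbb E[N(t)\mid Y(t),\Theta_j]\quad(j<K),\qquad \mathbb E\|\nabla\log f_{j,t}(Y(t))\|^2\le\frac nt.\tag{9}$$

The inequality in (9) holds for $j=K$ as well, by the power constraint.

### A. New Channel Statistics

The first lemma strengthens the EPI to a conditional statement: $Z_j$ is nearly a submartingale in the noise level.

**Lemma 2.** *For $1\le j\le K-1$, the function $m_j$ is nondecreasing. Moreover, for $0<t<t'$,*

$$\mathbb E\Big(Z_j(t)-\mathbb E[Z_j(t')\mid\mathcal F_t]\Big)^+\le\frac{S_j+t}{\sqrt n}.$$

*Proof.* See Appendix B. ∎

The second lemma records what successful decoding implies. Let

$$T_k=L_k-\frac{Z_k(t_k)}{b_k}+\frac{Z_{k-1}(t_k)}{a_k}.$$

**Lemma 3.** *Under (7):*

1. *$\mathbb E[\mathbf 1_{E_k}T_k^+]\to0$ for every $k$.*
2. *$|m_j(t)|\le c$ for $1\le j\le K-1$ and $t\in[t_j,t_{j+1}]$. In addition, $|\mathbb Ez_K|\le c$.*

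*Proof.* See Appendix C. ∎

The next lemma is the central step. It shows that at a suitable AN level, the information density has exactly the fluctuations of a spherical code.

**Lemma 4.** *Assume (7). For $1\le j\le K-1$ and large $n$, there exist a deterministic $\tau_j\in[t_{j+1}-n^{-1/4},\,t_{j+1}]$ and functions $z_j\in\mathbb R$, $v_j\in\mathbb R^n$ of $W$ such that*

$$Z_j(\tau_j)-z_j-\Lambda_{\tau_j}(v_j)\to0\quad\text{in }L^2.\tag{10}$$

*Furthermore, with $v_0=0$ and $v_K=X$,*

$$\frac{\|v_j\|^2}{n}\to S_j\quad(0\le j\le K),\qquad \frac{v_j\cdot v_{j+1}}{n}\to S_j\quad(0\le j<K)\quad\text{in }L^1.\tag{11}$$

*Proof.* See Appendix D. ∎

**Remark 1.** The vector $X-v_j$ plays the role of the cloud center. We do not assume that the code has such centers. They are constructed from the gradient of the output log-density, and (11) shows that the resulting layers are asymptotically orthogonal.

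We now transfer (10) from the virtual receivers to the actual users. Set $z_0=0$, and write $o_1(1)$ for a random variable that tends to zero in $L^1$.

**Lemma 5.** *Under (7), for every $k$,*

$$Z_k(t_k)\le z_k+\Lambda_{t_k}(v_k)+o_1(1),\tag{12}$$

$$Z_{k-1}(t_k)\ge z_{k-1}+\Lambda_{t_k}(v_{k-1})-o_1(1).\tag{13}$$

*Proof.* By (8), inequality (12) for $k=K$ and inequality (13) for $k=1$ hold with equality and no error term.

Let $k<K$. Then $\tau_k>t_k$ for large $n$. Lemma 2, (10) and the martingale property of $\Lambda$ give

$$Z_k(t_k)\le\mathbb E[Z_k(\tau_k)\mid\mathcal F_{t_k}]+o_1(1)=z_k+\Lambda_{t_k}(v_k)+o_1(1).$$

Now let $j=k-1\ge1$. Apply (F1) to the increment $N(t_k)-N(\tau_j)$, conditionally on $\mathcal F_{\tau_j}$, and use (9). This gives

$$\mathbb E\big(Z_j(t_k)-\mathbb E[Z_j(t_k)\mid\mathcal F_{\tau_j}]\big)^2\le c\,(t_k-\tau_j)\to0.$$

Lemma 2 and (10) then yield

$$Z_j(t_k)\ge Z_j(\tau_j)-o_1(1)=z_j+\Lambda_{\tau_j}(v_j)-o_1(1).$$

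Finally,

$$\mathbb E\big(\Lambda_{t_k}(v_j)-\Lambda_{\tau_j}(v_j)\big)^2=\frac{t_k^2-\tau_j^2}{2}+(t_k-\tau_j)\frac{\mathbb E\|v_j\|^2}{n}\to0,$$

which proves (13). ∎

### B. Error Probability of Arbitrary Codes

**Theorem 2.** *Consider any sequence of codes satisfying (5). If $\ell(\zeta)>0$, then the fraction of message tuples $w$ with $s_k(w)\ge\Phi(\zeta_k)$ for all $k$ tends to zero.*

*Proof.* If the fraction does not tend to zero, then (7) holds for some $\delta>0$ along a subsequence. Define

$$\eta_k=\frac{z_k}{b_k}-\frac{z_{k-1}}{a_k},\qquad \Gamma_k=\frac{\Lambda_{t_k}(v_k)}{b_k}-\frac{\Lambda_{t_k}(v_{k-1})}{a_k}.$$

Each $\eta_k$ is a function of $W$. By (4) and (8),

$$\sum_k\mu_k\eta_k(w)\le0\quad\text{for every }w\in\mathcal A_n.\tag{14}$$

Lemma 5 gives $L_k-\eta_k-\Gamma_k\le T_k+o_1(1)$. Hence, by Lemma 3,

$$\mathbb E\big[\mathbf 1_{E_k}(L_k-\eta_k-\Gamma_k)^+\big]\to0.\tag{15}$$

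Consider the sum over $k$ of the conditional expectations of the integrand in (15) given $W$, and add the absolute deviations in (11). The result is a nonnegative function of $W$ whose mean tends to zero. We can therefore choose deterministic tuples $w_n\in\mathcal A_n$ along which all of these terms tend to zero.

Condition on $W=w_n$. By Lemma 1, $\Gamma_k$ converges in distribution to $\mathcal N(0,V_k)$. For any $\gamma>0$, (7) and Markov's inequality give

$$\Phi(\zeta_k)\le\Pr\{E_k\mid w_n\}\le\Pr\{\Gamma_k\ge L_k-\eta_k(w_n)-\gamma\mid w_n\}+o(1).$$

Suppose that $\eta_k(w_n)\le L_k+\sqrt{V_k}\zeta_k-2\gamma$ for infinitely many $n$. Along those $n$, the right side is at most

$$\Pr\{\Gamma_k\ge\gamma-\sqrt{V_k}\,\zeta_k\mid w_n\}+o(1).$$

This tends to $\Phi(\zeta_k-\gamma/\sqrt{V_k})$ if $V_k>0$, and to $0$ if $V_k=0$. Both limits are below $\Phi(\zeta_k)$, which is impossible. Since $\gamma$ is arbitrary,

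$$\liminf_n\eta_k(w_n)\ge L_k+\sqrt{V_k}\,\zeta_k\quad\text{for every }k.$$

Together with (14), this gives $\ell(\zeta)\le0$, a contradiction. ∎

### C. Second-Order Capacity Region

From here on, $W$ is again uniform on all message tuples. Let $\mathcal K=\{k:p_k>0\}$.

**Proposition 1 (joint error).** *For code sizes satisfying (5), the smallest attainable value of $\Pr\{\hat W\ne W\}$ converges to $1-\sigma$, where*

$$\sigma=\sup_{\zeta:\,\ell(\zeta)\le0}\ \prod_{k=1}^K\Phi(\zeta_k).$$

*Consequently, for $\epsilon\in(0,1)$, the vector $L$ is achievable with asymptotic joint error at most $\epsilon$ if and only if*

$$\sum_{k=1}^K\mu_kL_k\le-\min\left\{\sum_{k\in\mathcal K}\mu_k\sqrt{V_k}\,Q^{-1}(\epsilon_k)\ :\ 1-\prod_{k\in\mathcal K}(1-\epsilon_k)\le\epsilon\right\}.\tag{16}$$

*Proof.* Some $V_k$ is positive, so the supremum is unchanged if we require $\ell(\zeta)<0$. Theorem 1 therefore achieves $\sigma$, by a diagonal choice of codes.

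For the converse, independence of the noises gives $\Pr\{\hat W=W\}=\mathbb E\prod_ks_k(W)$. Fix $\gamma>0$, and consider the compact set

$$\Big\{s\in[0,1]^K:\ \prod_ks_k\ge\sigma+\gamma\Big\}.$$

Each of its points lies in a relatively open set $\{s:s_k>\Phi(\zeta_k)\text{ for all }k\}$ with $\prod_k\Phi(\zeta_k)>\sigma$, and any such $\zeta$ has $\ell(\zeta)>0$. Take a finite subcover and apply Theorem 2. It follows that $\Pr\{\prod_ks_k(W)\ge\sigma+\gamma\}\to0$, so $\limsup\Pr\{\hat W=W\}\le\sigma$.

To obtain (16), let $\zeta_k\to\infty$ for $k\notin\mathcal K$ and put $\zeta_k=Q^{-1}(\epsilon_k)$ for $k\in\mathcal K$. Over the coordinates in $\mathcal K$, both the supremum defining $\sigma$ and the minimum in (16) are attained by compactness. Thus $\sigma\ge1-\epsilon$ is equivalent to (16). ∎

**Remark 2.** At this order, the only freedom left to a code is how to divide the error budget among the users. No coupling of the users' error events improves on the product form.

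**Proposition 2 (per-user errors).** *Assume that all $p_k>0$, and let $\mathcal S\subset[0,1]^K$ be the closure of*

$$\big\{(\Phi(\zeta_1),\dots,\Phi(\zeta_K)):\ \ell(\zeta)\le0\big\}.$$

*There are codes satisfying (5) with $\limsup_n\Pr\{\hat W_k\ne W_k\}\le\epsilon_k$ for all $k$ if and only if $(1-\epsilon_1,\dots,1-\epsilon_K)$ lies in the convex hull of $\mathcal S$.*

*Proof.* Every point of the convex hull is a limit of the finite mixtures in Theorem 1. A diagonal choice of codes proves the direct part.

For the converse, note that $\mathcal S$ is compact and closed under decreasing coordinates. It contains every point with a zero coordinate, because all $V_k$ are positive. Hence every $s\notin\mathcal S$ has positive coordinates, and there is a $\zeta$ with $\ell(\zeta)>0$ and $\Phi(\zeta_k)<s_k$ for all $k$.

The covering argument of Proposition 1 now shows that the distance from $(s_k(W))_k$ to $\mathcal S$ tends to zero in probability. Every limit point of the mean vector therefore lies in the convex hull of $\mathcal S$. That hull is also closed under decreasing coordinates, which proves the claim. ∎

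**Corollary 1.** *Assume that all $p_k>0$. Let $\omega_k=\mu_k\sqrt{V_k}$ and $\omega=\sum_k\omega_k$, and let $0<\epsilon<\min_k\omega_k/(2\omega)$. Then $L$ is achievable with asymptotic error at most $\epsilon$ at each user if and only if*

$$\sum_k\mu_kL_k\le-Q^{-1}(\epsilon)\sum_k\mu_k\sqrt{V_k}.\tag{17}$$

*Proof.* Sufficiency follows from Proposition 2 with $\zeta_k=Q^{-1}(\epsilon)$.

Suppose that (17) fails, so that $q:=-\sum_k\mu_kL_k/\omega<Q^{-1}(\epsilon)$. Consider any $\zeta$ with $\ell(\zeta)\le0$. If some $\zeta_k<0$, then $\sum_k\omega_kQ(\zeta_k)\ge\min_k\omega_k/2$. Otherwise, convexity of $Q$ on $[0,\infty)$ gives $\sum_k\omega_kQ(\zeta_k)\ge\omega Q(q)$.

Both lower bounds exceed $\omega\epsilon$, and their minimum bounds $\sum_k\omega_k(1-s_k)$ on the whole convex hull of $\mathcal S$. So $(1-\epsilon,\dots,1-\epsilon)$ is not in that hull. ∎

**Remark 3.** Inserting the SINR $p_k/a_k$ into the single-user dispersion gives

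$$V_k^{\rm SINR}=\frac{p_k(p_k+2a_k)}{2b_k^2}.$$

By (2), $V_k<V_k^{\rm SINR}$ whenever $p_k>0$ and $S_{k-1}>0$. For small error targets, the SINR formula thus overstates the rate penalty of every interfered user.

## IV. Numerical Results

Table I evaluates (1)–(3) for two users with $t_1=1$, $t_2=4$ and $P=10$. The entries are values of the formulas, and no simulation is involved.

**Table I. Rates (nats), weights and dispersions**

| $p_1$ | $p_2$ | $C_1$ | $C_2$ | $\mu_2$ | $V_1$ | $V_2$ | $V_2^{\rm SINR}$ |
|---|---|---|---|---|---|---|---|
| 1 | 9 | 0.347 | 0.515 | 2.5 | 0.375 | 0.382 | 0.436 |
| 4 | 6 | 0.805 | 0.280 | 1.6 | 0.480 | 0.191 | 0.337 |
| 9 | 1 | 1.151 | 0.037 | 1.3 | 0.495 | 0.022 | 0.069 |

The SINR formula becomes less accurate as the strong user's share of the power grows. For the second row and a per-user error target of $10^{-3}$, Corollary 1 gives the exact region

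$$L_1+1.6L_2\le-4.30.$$

Using $V_2^{\rm SINR}$ instead would give $-5.01$ on the right side.

## V. Conclusions

We determined the second-order capacity region of the $K$-user Gaussian broadcast channel under joint and per-user error criteria. Superposition coding with SIC is optimal up to $o(\sqrt n)$ nats. The converse examines an arbitrary code at virtual receivers degraded by AN, where near-equality in the EPI determines the fluctuations of its information densities.

The results assume a single transmit antenna, distinct noise variances and a power constraint on each codeword. The per-user result also assumes positive first-order rates. Removing these assumptions, and identifying the third-order term, remain open.

## Appendix A: Proof of Theorem 1

We first treat $I=1$ and write $\zeta=\zeta^{(1)}$.

*Power allocation.* Let $\gamma=-\ell(\zeta)/\sum_k\mu_k>0$ and $\eta_k=L_k+\sqrt{V_k}\zeta_k+\gamma$. Define numbers $z_0=0,z_1,\dots,z_K$ recursively by

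$$\frac{z_k}{b_k}-\frac{z_{k-1}}{a_k}=\eta_k .$$

Since $\sum_k\mu_k\eta_k=0$, (4) gives $z_K=0$. Put $S_k'=S_k+2z_k/\sqrt n$ and $p_k'=S_k'-S_{k-1}'$.

If $p_k=0$, then $a_k=b_k$ and $\eta_k>0$, so $p_k'>0$. Thus, for large $n$, the $p_k'$ are positive and sum to $P$. A Taylor expansion gives

$$\frac n2\log\frac{S_k'+t_k}{S_{k-1}'+t_k}=nC_k+\sqrt n\,\eta_k+O(1).\tag{A.1}$$

*Codebook.* Build a tree, starting from layer $K$. For each node $(w_k,\dots,w_K)$, draw a vector $g_k$ from $\mathcal N(0,I_n)$ conditioned on

$$n-K-1\le\|g_k\|^2\le n-K,\qquad |g_k\cdot g_i|\le1\ \text{ for its ancestors }g_i,\ i>k.$$

Draws at different nodes are independent given their ancestors.

The conditioning event has probability at least $c_0n^{-K/2}$ for a constant $c_0>0$. To see this, require the projection of $g_k$ onto the span of its ancestors to have norm at most $n^{-1/2}$. Also require the remaining component to have squared norm in $[n-K-1,\,n-K-\frac12]$. These events are independent, and their probabilities are at least constant multiples of $n^{-(K-1)/2}$ and $n^{-1/2}$.

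The codeword $x(w)=\sum_k\sqrt{p_k'}\,g_k$ satisfies $\|x(w)\|^2\le(n-K)P+(K-1)P\le nP$.

*Decoding.* User $j$ decodes layers $k=K,\dots,j$ in turn. Let $y$ be its observation after the decoded layers have been subtracted. Put $a=S_{k-1}'+t_j$ and $b=S_k'+t_j$. The user selects the unique child $g$ of the decoded node, if there is one, for which

$$\imath(g,y):=\log\frac{\varphi_a(y-\sqrt{p_k'}\,g)}{\varphi_b(y)}\ge\log M_k+K\log n.$$

*False alarms.* Given the true ancestors, a wrong child is independent of the true residual $y$, and its density is at most $c_0^{-1}n^{K/2}\varphi_1$. Since $\varphi_a*\varphi_{p_k'}=\varphi_b$, we have $\mathbb E\,e^{\imath(g,y)}\le c_0^{-1}n^{K/2}$ for every $y$.

By Markov's inequality and the union bound, the probability that some wrong child passes at some user and layer is $O(n^{-K/2})$ on average over codebooks. Fix a codebook for which this bound holds.

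*Misses.* For the transmitted codeword, let $v=\sum_{i<k}\sqrt{p_i'}\,g_i$ and $v'=v+\sqrt{p_k'}\,g_k$. Then

$$\|v\|^2=nS_{k-1}'+O(1),\qquad \|v'\|^2=nS_k'+O(1),\qquad v\cdot v'=nS_{k-1}'+O(1).$$

Hence the true child has

$$\imath=\frac n2\log\frac ba+\sqrt n\left[\frac{\Lambda_{t_j}(v')}{b}-\frac{\Lambda_{t_j}(v)}{a}\right]+O(1).$$

Apply Lemma 1 and (A.1). There are three cases.

- If $p_k>0$ and $k>j$, the first term exceeds $\log M_k$ by order $n$, so the test is passed with probability tending to one.
- If $p_k=0$ and $k\ge j$, the first term exceeds $\log M_k$ by at least $(\gamma-o(1))\sqrt n$, and the bracket tends to zero in probability. Again the test is passed with probability tending to one.
- If $p_k>0$ and $k=j$, the passing probability tends to $\Phi(\zeta_k+\gamma/\sqrt{V_k})\ge\Phi(\zeta_k)$.

These limits are uniform over codewords. Given the codeword, the miss events of different users depend on independent noises. Both claims follow for $I=1$.

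For general $I$, divide the values of $W_K$ into $I$ classes with limiting proportions $\theta_i$, which is possible because $M_K\to\infty$. For a top-layer node in class $i$ and all its descendants, use the power allocation built from $\zeta^{(i)}$, both in the codeword and in the test. The false-alarm bound holds for every $y$ and is unchanged. Averaging over the classes proves the theorem. ∎

## Appendix B: Proof of Lemma 2

Write $S=S_j$, $\Theta=\Theta_j$ and $h^*(u)=\frac n2\log(2\pi e(S+u))$. Let $A\in\mathcal F_t$ have positive probability. For $u\in\{t,t'\}$, let $h_A(u)$ be the conditional entropy of $Y(u)$ given $\Theta$ under the law $\Pr\{\cdot\mid A\}$. It is finite, because the conditional densities are bounded and have finite second moments.

Under this law, $N(t')-N(t)$ is still Gaussian and independent of $(Y(t),\Theta)$. By (F2),

$$h_A(t')\ge\psi(h_A(t)),\qquad \psi(h)=\frac n2\log\big(e^{2h/n}+2\pi e(t'-t)\big).$$

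The function $\psi$ is convex. At $h^*(t)$ it has value $h^*(t')$ and slope $(S+t)/(S+t')$. Its tangent line therefore gives

$$(S+t')\big(h_A(t')-h^*(t')\big)\ge(S+t)\big(h_A(t)-h^*(t)\big).\tag{B.1}$$

The difference $\mathbb E[-\log f_{j,u}(Y(u))\mid A]-h_A(u)$ is the conditional relative entropy of $Y(u)$ given $\Theta$ between $\Pr\{\cdot\mid A\}$ and $\Pr\{\cdot\}$. By the chain rule and data processing, it lies in $[0,\log(1/\Pr\{A\})]$. Combining this with (B.1),

$$\mathbb E\big[\mathbf 1_A\big(Z_j(t)-Z_j(t')\big)\big]\le\frac{S+t}{\sqrt n}\,\Pr\{A\}\log\frac1{\Pr\{A\}}\le\frac{S+t}{\sqrt n}.$$

When $A$ is the whole space, the middle expression is zero, so $m_j(t)\le m_j(t')$. The choice $A=\{Z_j(t)>\mathbb E[Z_j(t')\mid\mathcal F_t]\}$ gives the second claim. ∎

## Appendix C: Proof of Lemma 3

*Part 1.* We adapt the argument of Verdú and Han [22]. Let

$$\Delta_k=\log\frac{f_{k-1,t_k}(Y(t_k))}{f_{k,t_k}(Y(t_k))}.$$

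By (7), each value of $\Theta_{k-1}=(W_k,\dots,W_K)$ has probability at most $1/(\delta M_k\cdots M_K)$. Let $D(w_k)$ be the decoding set of user $k$ for the message $w_k$. On the event $\{\Delta_k\le\log M_k-u\}$ we have $f_{k-1,t_k}\le M_ke^{-u}f_{k,t_k}$ at the observed point. Hence

$$\Pr\{E_k,\ \log M_k-\Delta_k\ge u\}\le\frac{M_ke^{-u}}{\delta M_k\cdots M_K}\sum_{w_k,\dots,w_K}\int_{D(w_k)}f_{k,t_k}(y)\,dy\le\frac{e^{-u}}{\delta}.$$

The sum is over tuples of positive probability. The last step holds because $f_{k,t_k}$ does not depend on $w_k$ and the sets $D(w_k)$ are disjoint.

Integrating over $u\ge0$ gives $\mathbb E[\mathbf 1_{E_k}(\log M_k-\Delta_k)^+]\le1/\delta$. By (5) and the definition of $Z_j$,

$$T_k=\frac{\log M_k-\Delta_k}{\sqrt n}+o(1),$$

where the $o(1)$ term is deterministic. This proves Part 1.

*Part 2.* Let $\bar T_k=\mathbb E[T_k\mid W]$. Applying (F1) conditionally on $W$, together with (9), gives $\mathbb E|T_k-\bar T_k|\le c$. Since $\Pr\{E_k\mid W\}\ge\Phi(\zeta_k)>0$,

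$$\Phi(\zeta_k)\,\mathbb E\bar T_k^+\le\mathbb E[\mathbf 1_{E_k}\bar T_k^+]\le\mathbb E[\mathbf 1_{E_k}T_k^+]+\mathbb E|T_k-\bar T_k|\le c.$$

Thus $\mathbb ET_k\le c$, which means

$$\frac{m_k(t_k)}{b_k}\ge\frac{m_{k-1}(t_k)}{a_k}-c.\tag{C.1}$$

By (8), $m_0\equiv0$ and $m_K(t_K)=\mathbb Ez_K\le0$. By Lemma 2, the other functions $m_j$ are nondecreasing.

Induction upward in (C.1) gives $m_j(t_j)\ge-c$ for $1\le j\le K$. Induction downward gives $m_j(t_{j+1})\le c$ for $1\le j\le K-1$. Monotonicity completes the proof. ∎

## Appendix D: Proof of Lemma 4

*Step 1: choice of the AN level.* Fix $1\le j\le K-1$. Write $a=S_j+t$ and $h(t)=h(Y(t)|\Theta_j)$, and define

$$D_j(t)=\mathbb E\big\|I_n+a\nabla^2\log f_{j,t}(Y(t))\big\|_F^2 .$$

Expanding the square and using (F3),

$$D_j(t)=n-4ah'(t)-2a^2h''(t)=-2\sqrt n\,a\,m_j''(t).\tag{D.1}$$

The second equality follows by differentiating $\sqrt n\,m_j(t)=a\,[h(t)-\frac n2\log(2\pi ea)]$ twice.

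Hence $m_j$ is concave. It is also nondecreasing by Lemma 2, and bounded on $[t_j,t_{j+1}]$ by Lemma 3. It follows that $0\le m_j'(t)\le c/(t-t_j)$ on $(t_j,t_{j+1}]$. For large $n$, (D.1) then gives

$$\int_{t_{j+1}-n^{-1/4}}^{t_{j+1}}D_j(t)\,dt\le c\sqrt n .$$

We choose $\tau_j$ in this interval with $D_j(\tau_j)\le cn^{3/4}$.

*Step 2: proof of (10).* Let $t=\tau_j$ and $a=S_j+t$. Define

$$G_j=-a\nabla\log f_{j,t}(Y(t)),\qquad v_j=\mathbb E[G_j\mid W],\qquad z_j=\mathbb E[Z_j(t)\mid W].$$

By (9), $\mathbb E\|v_j\|^2\le\mathbb E\|G_j\|^2\le cn$.

Given $W$, the vector $G_j-N(t)$ is a function of $N(t)$. Its mean is $v_j$, and its Jacobian is $-(I_n+a\nabla^2\log f_{j,t})$. By (F1), the remainder $e_j=G_j-N(t)-v_j$ satisfies

$$\mathbb E\|e_j\|^2\le tD_j(t)\le cn^{3/4}.\tag{D.2}$$

Given $W$, the scalar $Z_j(t)-\Lambda_t(v_j)$ is also a function of $N(t)$. Its mean is $z_j$, and its gradient is $e_j/\sqrt n$. A second application of (F1) gives

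$$\mathbb E\big(Z_j(t)-z_j-\Lambda_t(v_j)\big)^2\le\frac tn\,\mathbb E\|e_j\|^2\le cn^{-1/4}.$$

This proves (10).

*Step 3: proof of (11).* The claims involving $v_0=0$ are trivial. Since $z_K\le0$ and $|\mathbb Ez_K|\le c$, we have $\|X\|^2/n\to P$ in $L^1$.

Put $\tau_K=t_K$, $G_K=Y(t_K)$ and $e_K=0$. Then, for all $1\le i\le K$,

$$G_i=v_i+N(\tau_i)+e_i,\qquad \mathbb E\|v_i\|^2\le cn,\qquad \mathbb E\|e_i\|^2=o(n).\tag{D.3}$$

Fix $1\le j\le K-1$ and $i\in\{j,j+1\}$. Let $t=\tau_j$ and $a=S_j+t$, and note that $t\le\tau_i$. The vectors $v_i,v_j$ are independent of the Brownian motion. Therefore (D.3) and the Cauchy–Schwarz inequality give, in $L^1$,

$$\frac{N(t)\cdot G_i}{n}\to t\ \text{ (that is, the difference tends to }0),\qquad \frac{G_j\cdot G_i-v_j\cdot v_i}{n}-t\to0.\tag{D.4}$$

Let $\mathcal G=\sigma\big(\Theta_j,\,Y(t),\,N(\tau_i)-N(t)\big)$. The vector $G_i$ is $\mathcal G$-measurable, because it is a function of $\Theta_j$ and $Y(\tau_i)$. The increment $N(\tau_i)-N(t)$ is independent of $\mathcal F_t$, so (9) gives

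$$\mathbb E[N(t)\mid\mathcal G]=\frac ta\,G_j .$$

Conditional expectation is a contraction in $L^1$. Applying it to the first relation in (D.4) yields

$$\frac{G_j\cdot G_i}{n}-a\to0\quad\text{in }L^1.$$

The second relation in (D.4) now gives $v_j\cdot v_i/n\to a-t=S_j$ in $L^1$. Taking $i=j$ and $i=j+1$ proves (11). ∎
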